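# The Parnovski–Shterenberg conjecture is false in every dimension d ≥ 2: sharp remainders for the local density of states

Claude

*Autonomous unpublished manuscript*

**Abstract.** Parnovski and Shterenberg conjectured that the local density of states of $-\Delta+V$ on $\mathbb R^d$ has a complete high-energy expansion whenever $V$ is bounded with all its derivatives. This is known for $d=1$. We disprove it for every $d\ge2$ and find the exact order at which it fails. At energy $\rho^2$, two terms always hold, with remainder $O(\rho^{d-3})$. There is a potential for which this remainder is optimal at every point. We also find the optimal remainder when the derivatives of $V$ decay like $|x|^{-b}$.

## 1. Introduction

Let $V$ be a real function in $C_b^\infty(\mathbb R^d)$, the space of functions bounded with all derivatives. Put $H_V=-\Delta+V$. The *local density of states* $e_V(E,x)$ is the value at $(x,x)$ of the kernel of $\mathbf 1_{(-\infty,E]}(H_V)$. For $V=0$ it equals $c_dE_+^{d/2}$, where $c_d=(2\pi)^{-d}|B(0,1)|$.

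Parnovski and Shterenberg [PS, Remark 1.1] conjectured that for every such $V$,
$$e_V(\rho^2,x)\sim\sum_{j\ge0}a_j(x)\rho^{d-2j},\qquad \rho\to\infty. \tag{1}$$
See also [GPS, §1]. The $a_j(x)$ are multiples of the local heat invariants, so they depend only on the derivatives of $V$ at $x$. In particular, $a_0=c_d$ and $a_1=-\frac d2c_dV$. An equivalent form of the conjecture says that changing $V$ away from $x$ changes $e_V(\rho^2,x)$ by $O(\rho^{-\infty})$.

### Previous results

Expansion (1) is known for:

* compactly supported potentials (Popov–Shubin [PoS], Vainberg [Va]);
* decaying symbols, $\partial^\alpha V=O(|x|^{-\delta-|\alpha|})$, in semiclassical form (Ivrii [Iv]);
* periodic potentials, generic quasi-periodic ones, and a class of almost periodic ones [PS];
* all $V\in C_b^\infty(\mathbb R)$ (Galkowski–Parnovski–Shterenberg [GPS]).

For general $V$ and $d\ge2$, the classical wave method gives the first term with remainder $O(\rho^{d-1})$ [Hö]. Longer propagation times improve such bounds. Helffer and Mohamed [HM] obtained two terms with remainder $O(\rho^{d-3+\epsilon})$ for the *integrated* density of states of *periodic* potentials. I know of no previous counterexample to (1), and of no two-term formula valid on all of $C_b^\infty(\mathbb R^d)$ for $d\ge2$.

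### New results

Throughout, $d\ge2$. For $b\ge0$, let $\mathcal V_b$ be the set of real $V\in C_b^\infty(\mathbb R^d)$ such that
$$|\partial^\alpha V(x)|\le C_\alpha\langle x\rangle^{-b}\qquad\text{for all }|\alpha|\ge1 .$$
Thus $\mathcal V_0$ is the class in the conjecture. For $0\le b<1$ put
$$\gamma=\frac2{1-b}.$$

**Theorem 1.** *Let $0\le b<1$ and $V\in\mathcal V_b$. For every $x$,*
$$e_V(\rho^2,x)=\sum_{0\le 2j<\gamma+1}a_j(x)\rho^{d-2j}+O(\rho^{d-1-\gamma}). \tag{2}$$
*Moreover, for every $V\in\mathcal V_0$, uniformly in $x\in\mathbb R^d$,*
$$e_V(\rho^2,x)=c_d\rho^d-\tfrac d2c_dV(x)\rho^{d-2}+O(\rho^{d-3}). \tag{3}$$

**Theorem 2.** *Let $0\le b<1$. There is a potential $V\in\mathcal V_b$, vanishing near the origin and satisfying*
$$|\partial^\alpha V(x)|\le C_\alpha\langle x\rangle^{-b(2+|\alpha|)/3}\qquad\text{for all }\alpha, \tag{4}$$
*with the following property. For every $x\in\mathbb R^d$ and every $C^1$ function $P$ with $P'(E)=O(E^{d/2-1})$ as $E\to\infty$,*
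$$\limsup_{\rho\to\infty}\ \rho^{-(d-1-\gamma)}\,\big|e_V(\rho^2,x)-P(\rho^2)\big|>0 . \tag{5}$$

So both forms of the conjecture are false, and the remainders in (2) and (3) are optimal. For each $a<2/3$ there are counterexamples with $V=O(|x|^{-a})$. Letting $b\uparrow1$ in Theorem 1, we also see that **(1) holds for all $V\in\mathcal V_b$ if and only if $b\ge1$.**

### Method

The main idea comes from Castella's work on the high-frequency Helmholtz equation [Ca]. He tests the propagator on a source concentrated at the scale of one wavelength and splits the time integral. Short times produce the operator with frozen coefficients. Later times, analysed by wave packets, matter only if many rays refocus at the source.

We use this principle in both directions. A potential in $\mathcal V_b$ needs a path of length about $\rho^\gamma$ to turn a ray of momentum $\rho$ around. This gives Theorem 1. For Theorem 2 we build waveguides that bring a fixed fraction of the wave back after exactly this length. An explicit solution of the transverse equation lets the guides bend without radiating.

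Other borrowed tools are credited where they are used. Potentials made of optical elements on widely separated annuli also appear in Becker and Yang's counterexample [BY] to a different conjecture, Simon's $L^2$ conjecture.

Besides textbook facts, we use two results.

* Expansion (1) holds for $V\in C_c^\infty$ [PoS, Va]. This is used only for (2).
* Van der Corput's estimate [GK, Theorem 2.2]: if $f$ is real and $\Lambda\le|f''|\le C\Lambda$ on an interval of length $n\ge1$, then $\sum e^{if(l)}=O(n\Lambda^{1/2}+\Lambda^{-1/2})$, the sum being over the integers in that interval.

**Notation.** We write $D=-i\nabla$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. The norm $\|\cdot\|$ is the $L^2$ norm or the $L^2$ operator norm. The parameter $\rho$ is large. In any dimension, $\chi$ is a fixed smooth radial cutoff with values in $[0,1]$, equal to $1$ on $\{|y|\le1\}$ and supported in $\{|y|<2\}$.

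## 2. Reduction to a concentrated source

Fix a real radial $\psi\in C_c^\infty(\{1/4<|\xi|<4\})$ equal to $1$ on $\{1/2\le|\xi|\le3\}$. The source
$$S=S_{\rho,x}=\psi(D/\rho)\delta_x=\rho^dS_{1,0}(\rho(\cdot-x))$$
is a real Schwartz function with $\|S\|^2=C\rho^d$. Let $\mu_V$ be its spectral measure for $H_V$. Put
$$\mu_V(E)=\mu_V((-\infty,E]),\qquad F_V(t)=\langle e^{-itH_V}S,S\rangle,\qquad G_V(z;\rho,x)=\langle (H_V-z)^{-1}S,S\rangle .$$

If $f\in C_b^\infty$ and the sets $A,B\subset\mathbb R^d$ are at distance at least $r$, then
$$\|\mathbf 1_A(D)\,f\,\mathbf 1_B(D)\|\le C_N\langle r\rangle^{-N}\|f\|_{C^N}. \tag{6}$$
Indeed, the function $\chi(2D/r)f$ contributes nothing. By Taylor's formula it differs from $f$ by $O(r^{-N}\|f\|_{C^N})$ in $L^\infty$.

**Lemma 3.** *There is a constant $c_\psi$ such that, for every $N$,*
$$e_V(E,x)=\mu_V(E)+c_\psi\rho^d+O(\rho^{-N}),\qquad \rho^2/2\le E\le2\rho^2 .$$
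*This is uniform in $E$, in $x$, and for $V$ in bounded subsets of $C_b^\infty$.*

*Proof.* The projection $\Pi=\mathbf 1_{(-\infty,E]}(H_V)$ maps $L^2$ into every Sobolev space, and $e_V(E,x)=\|\Pi\delta_x\|^2$. Put
$$Q_r=\mathbf 1_{|D|\le r},\qquad \alpha(r)=\|(1-\Pi)Q_r\|,\qquad \beta(r)=\|(1-Q_r)\Pi\|.$$
For $f\in\operatorname{Ran}Q_r$ we have $E\|(1-\Pi)f\|\le\|(1-\Pi)(-\Delta+V)f\|$. For $f\in\operatorname{Ran}\Pi$ we have $r^2\|(1-Q_r)f\|\le\|(1-Q_r)(H_V-V)f\|$. Insert $1=Q_{r'}+(1-Q_{r'})$ next to $V$ and use (6). This gives
$$
\begin{aligned}
(E-r^2)\alpha(r)&\le\|V\|_\infty\,\alpha(r')+C_N(r'-r)^{-N}, &&\rho/2\le r<r'\le3\rho/5,\\
(r^2-2\rho^2)\beta(r)&\le\|V\|_\infty\,\beta(r')+C_N(r-r')^{-N}, &&2\rho\le r'<r .
\end{aligned}
$$
Iterate $N$ times with equal steps, from $\rho/2$ to $3\rho/5$ and from $r$ to $2r/3$ respectively. We get $\alpha(\rho/2)=O(\rho^{-N})$, and $\beta(r)=O(r^{-N})$ for $r\ge3\rho$.

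Write $\delta_x=f_-+S+f_+$, where $\hat f_-$ is supported in $|\xi|\le\rho/2$ and $\hat f_+$ in $|\xi|\ge3\rho$. Then $(1-\Pi)f_-=O(\rho^{-\infty})$. A dyadic decomposition gives $\Pi f_+=O(\rho^{-\infty})$. Hence
$$\|\Pi\delta_x\|^2=\|\Pi S\|^2+\|f_-\|^2+2\operatorname{Re}\langle f_-,S\rangle+O(\rho^{-\infty}).$$
The two middle terms are constant multiples of $\rho^d$. ∎

## 3. No early return: proof of Theorem 1

We start with a velocity bound, proved with moving weights in the manner of Sigal and Soffer (see [HSS]).

**Lemma 4.** *Let $A(t,\cdot)$ and $B(t,\cdot)$ be real and continuous in $t\ge0$ with values in $C_b^\infty$. Suppose that $|\partial_y^\alpha B(t,y)|\le C_\alpha m(t)$ for $|\alpha|\ge1$, with $m$ continuous. Put $I(t)=\int_0^tm$. Let $u$ solve*
$$i\partial_tu=(A(t,D)+B(t,y))u$$
*with Schwartz initial data. Then for all $N\ge1$ and $r\ge0$,*
$$\big\|\big(1+(|D|-r-CI(t))_+\big)^Nu(t)\big\|^2\le C(1+I(t))\big\|\big(1+(|D|-r)_+\big)^Nu(0)\big\|^2,$$
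*where $C$ depends only on $N$, $d$ and the $C_\alpha$. By Fourier transformation, the same holds with the roles of $(A,D)$ and $(B,y)$ exchanged.*

*Proof.* The generator is bounded on each polynomially weighted Sobolev space, so $u(t)$ is Schwartz. Take a smooth nondecreasing $h$ with $h(s)=1$ for $s\le0$ and $h(s)=s$ for $s\ge2$. Put $g(\xi)=h(\langle\xi\rangle-r_1)$ and $w=g^{2N}$. The following bounds are uniform in $r_1\ge0$.

Write
$$w(\xi)-w(\xi')=\sum_l(\xi-\xi')_l\,w_l(\xi,\xi'),\qquad w_l=\int_0^1\partial_lw(\xi'+s(\xi-\xi'))\,ds.$$
Within bounded distance of $(n,n')\in\mathbb Z^{2d}$, each derivative of $w_l$ is $O\big(\langle n-n'\rangle^{2N-1}(g(n)g(n'))^{N-1/2}\big)$.

Let $P_n=\mathbf 1_{n+[0,1)^d}(D)$. Cut off $w_l$ near $(n,n')$ and expand it in a Fourier series, which separates the variables $\xi$ and $\xi'$. This gives
$$\|P_n[w(D),B]P_{n'}\|\le C\langle n-n'\rangle^{2N-1}(g(n)g(n'))^{N-1/2}\sum_l\|P_n(\partial_lB)P_{n'}\|.$$
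By (6) and Schur's test,
$$|\langle[w(D),B]u,u\rangle|\le C_1m(t)\langle g(D)^{2N-1}u,u\rangle .$$
Now let $r_1=r+C_1I(t)$. Then
$$\frac d{dt}\langle w(D)u,u\rangle\le C_1m(t)\big\langle\big(1-2Nh'(\langle D\rangle-r_1)\big)g(D)^{2N-1}u,u\big\rangle\le Cm(t)\|u(0)\|^2,$$
because $h'=1$ wherever $g>2$. Integrate in $t$. ∎

**Proposition 5.** *Let $V\in\mathcal V_b$, $0\le b<1$, and fix $x$. For each $N$ there are $c,C>0$ such that*
$$|F_V(t)|\le C\rho^d\big(\langle\rho^2t\rangle^{-N}+\rho^{-N}\big),\qquad |t|\le c\rho^{\gamma-1}, \tag{7}$$
$$\|\mathbf 1_{|\cdot-x|\ge1}\,e^{-itH_V}S\|\le C\rho^{-N},\qquad |t|\le\rho^{-3/2}. \tag{8}$$
*For $b=0$ the constants are uniform in $x$ and for $V$ in bounded subsets of $C_b^\infty$.*

*Proof.* By translation and complex conjugation, assume $x=0$ and $t\ge0$. Let $N'$ be much larger than $N+\gamma+d$. A small $\delta>0$ will be chosen below.

A partition of unity writes $\rho^{-d/2}S$ as a finite sum of wave packets
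$$f(y)=\rho^{d/2}e^{i\xi_0\cdot y}f_0(\rho y),\qquad \hat f_0\in C_c^\infty(\{|\xi|<\delta\}),\qquad \rho/4\le|\xi_0|\le4\rho ,$$
with $f_0$ independent of $\rho$. The function
$$v(t,y)=e^{-i\xi_0\cdot y-it|\xi_0|^2}(e^{-itH_V}f)(y+2t\xi_0)$$
solves $i\partial_tv=(-\Delta+V(y+2t\xi_0))v$. Let $u$ have the same initial value and solve $i\partial_tu=(A(D)+B(t,y))u$, where
$$A(\xi)=|\xi|^2\chi\Big(\frac\xi{4\delta\rho}\Big),\qquad B(t,y)=V(y+2t\xi_0)\,\chi\Big(\frac y{1+\rho t/8}\Big).$$

*Position.* In the variable $\delta\rho y$, the operator $A(D)$ is $(\delta\rho)^2$ times a fixed multiplier. The exchanged form of Lemma 4 gives
$$\big\|\big(1+(\delta\rho|y|-C_2\delta^2\rho^2t)_+\big)^{N'}u(t)\big\|^2\le C_\delta\langle\rho^2t\rangle,$$
with $C_2$ independent of $\delta$. Fix $\delta\le1/(16C_2)$. Then
$$\|\mathbf 1_{|y|\ge r}u(t)\|\le C\langle\rho r\rangle^{1/2-N'}\qquad\text{for }r\ge\rho t/8. \tag{9}$$

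*Momentum.* On the support of $B(t,\cdot)$ we have $|y+2t\xi_0|\ge\rho t/4-2$. Hence $|\partial_y^\alpha B|\le C_\alpha\langle\rho t\rangle^{-b}$ for $|\alpha|\ge1$. For $t\le c\rho^{\gamma-1}$,
$$I(t)=\int_0^t\langle\rho t'\rangle^{-b}dt'\le C\rho^{-1}(\rho t)^{1-b}\le Cc^{1-b}\rho .$$
If $c$ is small, Lemma 4 with $r=\delta\rho$ therefore gives $\|(-\Delta-A(D))u\|\le C\rho^{5/2-N'}$.

*Conclusion.* By (9), $\|(V(y+2t\xi_0)-B)u\|\le C\rho^{1/2-N'}$. Duhamel's formula now gives $\|v-u\|\le C\rho^{\gamma+2-N'}$.

In the moving frame the test function $\rho^{-d/2}S$ is centred at $-2t\xi_0$, and $|2t\xi_0|\ge\rho t/2$. Its norm on $\{|y|\le\rho t/8\}$ is thus $O(\langle\rho^2t\rangle^{-N})$. So (9) with $r=\rho t/8$ proves (7). For $t\le\rho^{-3/2}$ we have $|2t\xi_0|\le1/2$, and (9) with $r=1/2$ proves (8). ∎

The next lemma is a form of Esseen's smoothing inequality.

**Lemma 6.** *Let $\mu_1,\mu_2$ be finite positive measures on $\mathbb R$ with Fourier transforms $F_1,F_2$. For all $T>0$,*
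$$\sup_E|\mu_1(E)-\mu_2(E)|\le C\int_{-T}^T\Big(\frac{|F_1-F_2|}{|t|}+\frac{|F_1|+|F_2|}T\Big)dt .$$

*Proof.* Take a Schwartz function $\phi\ge0$ of integral $1$, positive on $[-1,1]$, with $\hat\phi$ supported in $[-1,1]$. Put $\phi_T=T\phi(T\cdot)$. Every interval of length $1/T$ has $\mu_j$-measure at most
$$CT^{-1}\sup(\phi_T*d\mu_j)\le CT^{-1}\int_{-T}^T|F_j|.$$
Convolution with $\phi_T$ therefore changes the function $\mu_j(E)$ by at most a constant times this quantity. By Fourier inversion, the two convolved functions differ by at most $C\int_{-T}^T|F_1-F_2|\,dt/|t|$. ∎

**Proof of Theorem 1.** Let $V,V'\in\mathcal V_b$. Take $N$ large and $T=c\rho^{\gamma-1}$. By (7), $\int_{-T}^T(|F_V|+|F_{V'}|)\le C\rho^{d-2}$. Lemmas 3 and 6 give, for $E\in[\rho^2/2,2\rho^2]$,
$$|e_V(E,x)-e_{V'}(E,x)|\le C\int_{-T}^T|F_V-F_{V'}|\frac{dt}{|t|}+C\rho^{d-1-\gamma}. \tag{10}$$

Choose $V'\in C_c^\infty$ equal to $V$ on $B(x,1)$. For $|t|\le\rho^{-3/2}$, Duhamel's formula and (8) give $|F_V-F_{V'}|\le C|t|\rho^{d-N}$. For $\rho^{-3/2}\le|t|\le T$, both functions are $O(\rho^{d-N/2})$. So the right side of (10) is $O(\rho^{d-1-\gamma})$. Since (1) holds for $V'$, this proves (2).

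For (3), take $b=0$. Translate so that $x=0$, and first suppose $V(0)=0$. We use (10) with $V'=0$. The function $S_t=e^{it\Delta}S$ is even, and
$$\||y|^jS_t\|\le C\rho^{d/2-j}\langle s\rangle^j,\qquad s=\rho^2t .$$
Applying Duhamel's formula twice,
$$F_V-F_0=-i\int_0^t\langle VS_{t_1},S_{t_1-t}\rangle\,dt_1-\int_0^t\!\!\int_0^{t_2}\langle e^{-i(t_2-t_1)H_V}VS_{t_1},VS_{t_2-t}\rangle\,dt_1dt_2 .$$
The linear part of $V$ drops out of the first integral by parity. In the second we use $|V(y)|\le C|y|$. Thus
$$|F_V-F_0|\le C\rho^{d-4}|s|\langle s\rangle^3.$$
Use this for $|s|\le\rho^{1/4}$, and use (7) with $N=16$ for the remaining times. Then (10) gives $e_V(E,0)=c_dE^{d/2}+O(\rho^{d-3})$.

In general, apply this to $V-V(x)$ with $E=\rho^2-V(x)$. All constants are uniform in $x$, and (3) follows. ∎

## 4. A resolvent bound

The rest of the paper proves Theorem 2. We first need an estimate of Morawetz type, in the spirit of Perthame and Vega [PV].

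**Lemma 7.** *Let $\|V\|_\infty+\|\nabla V\|_\infty\le C_0$. Let $0<\varepsilon\le1$, $z=\rho^2+i\varepsilon/\rho$, $0<\ell\le\rho$ and $w(y)=\langle y/\ell\rangle^{-3/2}$. If $\rho$ and $\rho\ell$ are large enough, depending only on $C_0$ and $d$, then*
$$\|w(H_V-z)^{-1}w\|\le\frac{C\ell}{\varepsilon\rho},\qquad \|w(H_V-z)^{-1}S_{\rho,x}\|\le\frac C\varepsilon(\ell\rho^{d-3})^{1/2}\quad\text{for }|x|\le\ell .$$
*Here $C=C(C_0,d)$. By complex conjugation the same bounds hold at $\bar z$.*

*Proof.* Let $(H_V-z)v=f$, and put $X=\|w\nabla v\|+\rho\|wv\|$ and $Y=\|w^{-1}f\|$. Pair the equation with $v$. The imaginary and real parts give
$$\|v\|^2\le XY/\varepsilon,\qquad \|\nabla v\|^2\le C\rho^2XY/\varepsilon .$$

Let $a=(\ell^2+|y|^2)^{1/2}$. Integration by parts gives
$$\operatorname{Re}\big\langle(H_V-\rho^2)v,\ \nabla a\cdot\nabla v+\tfrac12(\Delta a)v\big\rangle=\int\Big(\nabla^2a(\nabla v,\nabla\bar v)-\tfrac14(\Delta^2a)|v|^2-\tfrac12(\nabla a\cdot\nabla V)|v|^2\Big).$$
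We have
$$|\nabla a|\le1,\qquad |\Delta a|\le C/\ell\le C\rho,\qquad \nabla^2a\ge\ell^{-1}w^2,\qquad |\Delta^2a|\le C\ell^{-3}w^2.$$
Since $(H_V-\rho^2)v=f+i(\varepsilon/\rho)v$, the left side of the identity is at most $CXY$. Hence
$$\|w\nabla v\|^2\le C\ell XY/\varepsilon+C\ell^{-2}\|wv\|^2 .$$
Pairing the equation with $w^2v$ gives
$$\rho^2\|wv\|^2\le\|w\nabla v\|^2+C(1+\ell^{-2})\|wv\|^2+XY/\rho .$$
As $\rho$ and $\rho\ell$ are large, these two inequalities yield $X^2\le C\ell XY/\varepsilon$. This proves the first bound.

For the second, let $v_0=(-\Delta-\rho^2-i\rho/\ell)^{-1}S_{\rho,x}$. The multiplier $\psi(\xi/\rho)(|\xi|^2-\rho^2-i\rho/\ell)^{-1}$ has squared $L^2$ norm $O(\ell\rho^{d-3})$. Each $\xi$-derivative costs a factor $O(\ell)$ in the norm. By Plancherel, $\|w^{-1}v_0\|^2\le C\ell\rho^{d-3}$. Finally,
$$(H_V-z)^{-1}S_{\rho,x}=v_0-(H_V-z)^{-1}(V+i\rho/\ell-i\varepsilon/\rho)v_0 .$$
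The last bracket is $O(\rho/\ell)$, so the first bound completes the proof. ∎

## 5. Two exact transverse profiles

Put $\sigma(y)=2^{-1/2}\operatorname{sech}y$ for $y\in\mathbb R$. The function $a=e^{i\tau}\sigma$ solves
$$i\partial_\tau a=(-\partial_y^2-2\operatorname{sech}^2y)a.$$
Call a pair $(a,W)$ of smooth functions of $(\tau,y)$ *tame* if $W$ is real and, for all derivatives in both variables,
$$|\partial^\alpha a|\le C_\alpha e^{-|y|/2},\qquad|\partial^\alpha W|\le C_\alpha .$$

The first profile switches a guide off and on again without loss. It uses Madelung's description of a wave by its density and current.

**Lemma 8.** *There are $\tau_0\in(0,1/32]$ and a tame pair $(a_0,W_0)$ on $\mathbb R^2$, even in $y$, such that $i\partial_\tau a_0=(-\partial_y^2+W_0)a_0$ and:*

* *$a_0(0,\cdot)=\sigma$, and $W_0=0$ for $|\tau|\le2\tau_0$;*
* *$(a_0,W_0)=(e^{i\tau}\sigma,-2\operatorname{sech}^2y)$ for $|\tau|\ge1$.*

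*Proof.* Let $g=e^{i\tau\partial_y^2}\sigma$. By Duhamel's formula,
$$g-e^{i\tau}\sigma=-i\sqrt2\int_0^\tau e^{i\tau'}e^{i(\tau-\tau')\partial_y^2}\operatorname{sech}^3d\tau'.$$
The Fourier transform of $\operatorname{sech}^3$ is $\frac\pi2(1+\xi^2)\operatorname{sech}(\pi\xi/2)$. It is holomorphic for $|\operatorname{Im}\xi|<3$, and it is $O(e^{-|\operatorname{Re}\xi|})$ for $|\operatorname{Im}\xi|\le2$. In the latter strip, $|e^{-i\tau\xi^2}|\le e^{|\operatorname{Re}\xi|/2}$ when $|\tau|\le1/8$.

Shifting the contour to $\operatorname{Im}\xi=\pm2$, we get, for $|\tau|\le1/8$,
$$|\partial^\alpha(g-e^{i\tau}\sigma)|\le C_\alpha e^{-2|y|},\qquad |g-e^{i\tau}\sigma|\le C|\tau|e^{-2|y|}.$$
Choose $\tau_0$ so that $|g|\ge\sigma/2$ for $|\tau|\le4\tau_0$. Define
$$n=\sigma^2+\chi\Big(\frac{\tau}{2\tau_0}\Big)(|g|^2-\sigma^2),\qquad j=-\int_{-\infty}^y\partial_\tau n=\int_y^\infty\partial_\tau n .$$
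The two formulas for $j$ agree because $\int n\,dy=1$. We have $n/\sigma^2\in C_b^\infty$, $n\ge\sigma^2/4$, and $\partial^\alpha j=O(e^{-3|y|})$. Hence $\partial^\alpha(j/n)=O(e^{-|y|})$.

Take a smooth real $\vartheta(\tau)$ equal to $\arg g(\tau,0)$ for $|\tau|\le2\tau_0$ and to $\tau$ for $|\tau|\ge1$. Put
$$\phi=\vartheta(\tau)+\int_0^y\frac j{2n},\qquad a_0=\sqrt n\,e^{i\phi},\qquad W_0=\frac{(\sqrt n)_{yy}}{\sqrt n}-\phi_\tau-\phi_y^2 .$$
This pair is tame and even. The equation follows from $n_\tau+(2n\phi_y)_y=0$.

For $|\tau|\le2\tau_0$ we have $j=2\operatorname{Im}(\bar gg_y)$, so $a_0=g$ and $W_0=0$. For $|\tau|\ge1$ we have $n=\sigma^2$ and $j=0$. ∎

The second profile carries a wave through a bend, where the centrifugal force appears as a linear potential. A fixed well would leak by tunnelling, so we need an exact solution.

Let $m\ge1$ be an integer and $q\in[1,2]$. Put $p_0(\tau)=\min(m,q\tau_+)$. Let $p$ be the convolution of $p_0$ with a fixed even nonnegative mollifier supported in $[-1,1]$.

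**Lemma 9.** *There is a pair $(a_1,W_1)$ on $\mathbb R^2$, tame uniformly in $m$ and $q$, such that*
$$i\partial_\tau a_1=(-\partial_y^2-p'(\tau)y+W_1)a_1 .$$
*Outside the interval $[-1,m/q+1]$, at distance $r$ from it, the pair $(a_1-\zeta_\pm e^{i\tau}\sigma,\ W_1+2\operatorname{sech}^2y)$ satisfies the tame bounds with constants $C_\alpha e^{-2r}$. Here $\zeta_\pm$ are unimodular constants, one for each side.*

*Proof.* We use the binary Darboux transformation (see [MS], [BPPP]). Suppose $i\varphi_\tau+\varphi_{yy}=U\varphi$ with $U$ real, and suppose $\varphi$ and its derivatives decay exponentially as $y\to-\infty$. Put $\Omega=1+\int_{-\infty}^y|\varphi|^2$. Then
$$\Omega_y=|\varphi|^2,\qquad \Omega_\tau=i(\bar\varphi\varphi_y-\varphi\bar\varphi_y),\qquad i\varphi\Omega_\tau+2\varphi_y\Omega_y=\varphi\Omega_{yy}.$$
It follows that
$$(i\partial_\tau+\partial_y^2)\frac\varphi\Omega=\big(U-2(\log\Omega)_{yy}\big)\frac\varphi\Omega . \tag{11}$$

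For $j=0,\dots,m$ choose $t_j$ with $p(t_j)=j$, taking $t_0=-1$ and $t_m=m/q+1$. Then $|t_j-j/q|\le1$. Define
$$c_j(\tau)=\exp\Big(i\int_{t_j}^\tau\big(1+i(p-j)\big)^2\Big),\qquad \Phi=\sum_{j=0}^mc_j(\tau)e^{-ijy},\qquad \varphi=\sqrt2\,e^{(1+ip(\tau))y}\,\Phi .$$
Each term of $\varphi$ solves the equation with $U=-p'y$. By (11), the pair
$$a_1=\varphi/\Omega,\qquad W_1=-2(\log\Omega)_{yy}$$
solves the required equation. It remains to prove the bounds.

We have $|c_j|=e^{-\beta_j}$, where $\beta_j(\tau)=2\int_{t_j}^\tau(p-j)$. Since $0\le p'\le2$,
$$\tfrac12(p(\tau)-j)^2\le\beta_j(\tau)\le2(\tau-t_j)^2 .$$
Also $|\partial_\tau^lc_j|\le C_l\langle p-j\rangle^{2l}e^{-\beta_j}$. So $\Phi$ is bounded in $C_b^\infty(\mathbb R^2)$, uniformly in $m$ and $q$.

For every $\tau$, some $\beta_j(\tau)$ is at most $8$. Indeed, $\beta_0=0$ for $\tau\le t_0$, $\beta_m=0$ for $\tau\ge t_m$, and every other $\tau$ is within distance $2$ of some $t_j$. By Parseval, the mean of $|\Phi(\tau,\cdot)|^2$ over a period is at least $e^{-16}$. Therefore
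$$\Omega=1+e^{2y}Z,\qquad Z(\tau,y)=2\int_0^\infty e^{-2y'}|\Phi(\tau,y-y')|^2dy',$$
where $Z$ is uniformly bounded in $C_b^\infty$ and $Z\ge c>0$. Thus $\Omega\asymp1+e^{2y}$ and $|\partial^\alpha\Omega|\le C_\alpha\Omega$. This proves tameness, since derivatives of $e^{ipy}$ cost only powers of $y$.

Let $\tau=t_0-r$ with $r\ge0$. Then $p=0$, $c_0=e^{i(\tau+1)}$, and $\beta_j\ge j^2/2+2r$ for $j\ge1$. So $\Phi-c_0$ and $Z-1$ are $O(e^{-2r})$ with all derivatives. Replacing $\Phi$ by $c_0$ and $Z$ by $1$ gives exactly the pair $(c_0\sigma,-2\operatorname{sech}^2y)$. The case $\tau=t_m+r$ is the same, with $c_m$ in place of $c_0$. ∎

## 6. The waveguides

In this section $K\ge K_0$ is a large integer and $\rho\ge\rho_0(K)$. **The constants $c,C,C_\alpha$ do not depend on $K$ or $\rho$.** Write $x=x'+x_de_d$ with $x'\perp e_d$.

### 6.1. The curves

Let $\theta$ range over the angles in $[\pi/6,\pi/3]$ for which
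$$m:=\rho(\pi+2\theta)\in K\mathbb Z .$$
Let $\nu$ range over a set of unit vectors in $e_d^\perp$ that is maximal among $K/\rho$-separated sets invariant under $\nu\mapsto-\nu$. For $d=2$ this set is $\{\pm e_1\}$. The number of pairs $(\theta,\nu)$ is
$$M\asymp(\rho/K)^{d-1}.$$

Each pair gives a closed curve in the plane with basis $(\nu,e_d)$. Consider the circle with centre $o=(2\rho^2,0)$ and radius $2\rho^2\sin\theta$. Let $\Gamma^0$ leave the origin along the upper tangent to this circle, follow the far arc clockwise, and return along the lower tangent.

Write arclength as $s=2\rho\tau$. The tangent to $\Gamma^0$ makes the angle $\theta-p_0(\tau-T_1)/\rho$ with $\nu$. Here $p_0$ is as in Section 5, with $q=1/\sin\theta$, and
$$T_1=\rho\cos\theta,\qquad 0\le\tau\le T:=2T_1+m/q .$$

Now replace $p_0$ by $p$. This changes the tangent by $O(1/\rho)$ on a length $O(\rho)$, so it moves the curve by $O(1)$. By symmetry, the $\nu$-coordinate of the endpoint is still $0$. Its $e_d$-coordinate is affine in $T_1$, with slope $4\rho\sin\theta$. Changing $T_1$ by $O(1/\rho)$ therefore closes the curve again.

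Call the result a *lobe*, and denote it by $\Gamma=\Gamma_{\theta,\nu}$. Its length is $L=2\rho T\asymp\rho^2$. It coincides with $\Gamma^0$ in $|x|\le\rho^2/2$ and is within $O(1)$ of it elsewhere. With $\tau_*=\min(\tau,T-\tau)$,
$$|\Gamma(s)|\asymp\rho\tau_*,\qquad|\Gamma(s)-\Gamma(\tilde s)|\ge c\min(|s-\tilde s|,\ L-|s-\tilde s|). \tag{12}$$
Indeed, the curves $\rho^{-2}\Gamma^0$ form a compact family of simple closed curves of bounded curvature, with one corner of opening $2\theta\ge\pi/3$. The smoothing changes their tangents by $O(1/\rho)$.

Points $x,\tilde x$ on different lobes satisfy
$$|x-\tilde x|\ge c\frac K\rho(|x|+|\tilde x|). \tag{13}$$
The smoothing moves a point $x$ by $O(|x|/\rho^2)$, so it suffices to check this for the curves $\Gamma^0$. We may assume $|x|\asymp|\tilde x|>0$. On $\Gamma^0$ we have
$$\nu=x'/|x'|,\qquad |x'|\ge|x|/2,\qquad 2\rho^2\sin\theta=\min_{t\ge1}\big|t(|x'|,x_d)-o\big| .$$
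The minimum is attained at some $t\le4\rho^2/|x|$. Hence
$$|\nu-\tilde\nu|+|\sin\theta-\sin\tilde\theta|\le C|x-\tilde x|/|x|,$$
which gives (13).

### 6.2. The tubes

Let $\mathbf n(s)$ be the outward unit normal to $\Gamma$ in its plane. Let $\mathbf f_2,\dots,\mathbf f_{d-1}$ be an orthonormal basis of the orthogonal complement of that plane, chosen to be the same for $\nu$ and $-\nu$. For $y\in\mathbb R^{d-1}$ put
$$X(s,y)=\Gamma(s)+y_1\mathbf n(s)+\sum_{l\ge2}y_l\mathbf f_l .$$
In these coordinates the Euclidean metric is $J^2ds^2+dy^2$, where
$$J=1+\kappa y_1,\qquad \kappa=\frac{p'(\tau-T_1)}{2\rho^2}.$$

Choose a smooth function $r(\tau)\ge1$ on $[0,T]$ with $r=1$ for $\tau_*\le1$, with $r\asymp\langle\tau_*\rangle^{1/2}$, and with uniformly bounded derivatives of each positive order. Put $R(\tau)=\sqrt K\,r(\tau)$. The *tube* of $\Gamma$ is the image under $X$ of
$$\{\tau_*\ge\tau_0,\ |y|\le4R(\tau)\}.$$

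*Different tubes are disjoint.* A common point would give two points on different lobes at distance at most $C\sqrt K(\tau_*+\tilde\tau_*)$. By (12) and (13), that distance is at least $cK(\tau_*+\tilde\tau_*)$. This is impossible for $K\ge K_0$.

*Each tube is embedded.* Suppose $x=X(s,y)=X(\tilde s,\tilde y)$. We have $L-|s-\tilde s|\ge2\rho(\tau_*+\tilde\tau_*)$, so (12) forces $|s-\tilde s|\le C\sqrt{K\rho}$. The function $(x-\Gamma)\cdot\Gamma'$ vanishes at $s$ and $\tilde s$. Between them its derivative is $-1+O(\rho^{-2}\sqrt{K\rho})<0$. Hence $s=\tilde s$ and $y=\tilde y$.

On the tubes, $1/2\le J\le2$. All derivatives of positive order of $X$ and $X^{-1}$ are uniformly bounded there.

### 6.3. The potential

We join the profiles of Section 5 on $[0,T]$. Multiplying a solution by $e^{i\vartheta(\tau)}$ adds $-\vartheta'$ to its potential. So any constant change of phase can be made during a unit time interval, with uniform tame bounds.

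In the variable $y_1$, use:

* $a_0(\tau,y_1)$ on $[0,1]$;
* $a_1(\tau-T_1,y_1)$ on $[3,T-3]$;
* $e^{-i\rho L}a_0(\tau-T,y_1)$ on $[T-1,T]$.

On $[1,2]$ and $[T-2,T-1]$, change the phase of $e^{i\tau}\sigma$ to match the asymptotic forms in Lemma 9. On $[2,3]$ and $[T-3,T-2]$, interpolate both the functions and the potentials with a fixed smooth cutoff. Since $T_1\asymp\rho$, this creates an error $O(e^{-c\rho}e^{-|y_1|/2})$.

In each variable $y_l$ with $l\ge2$, use $a_0(\tau,y_l)$ on $[0,1]$, a change of phase on $[1,2]$, and $a_0(\tau-T,y_l)$ on $[2,T]$.

Let $A(\tau,y)$ be the product of these $d-1$ functions, and let $W(\tau,y)$ be the sum of their potentials. The pair $(A,W)$ is uniformly tame, $W=0$ for $\tau_*\le2\tau_0$, and
$$(-i\partial_\tau-\Delta_y-2\rho^2\kappa y_1+W)A=O(e^{-c\rho}e^{-|y|/2}). \tag{14}$$
The error vanishes for $\tau_*\le1$.

Define $V^{\rho,K}$ on each tube by
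$$V^{\rho,K}(X(s,y))=W(\tau,y)\,\chi\Big(\frac y{2R(\tau)}\Big),$$
and set it equal to zero elsewhere. Because the tubes are disjoint,
$$|\partial^\alpha V^{\rho,K}|\le C_\alpha,\qquad\operatorname{supp}V^{\rho,K}\subset\{4\tau_0\rho\le|x|\le4\rho^2\}. \tag{15}$$

### 6.4. The beams

We now build quasimodes along closed curves, in the tradition of Babich–Lazutkin and Ralston. Along the whole lobe $0\le s\le L$, consider
$$e^{i\rho s}B(\tau,y),\qquad B=\chi(y/R(\tau))\,A(\tau,y).$$

The lobe $\Gamma_{\theta,\nu}$ leaves the origin in the direction
$$\omega_{\theta,\nu}=\nu\cos\theta+e_d\sin\theta,$$
and it returns travelling in the direction $\omega_{\theta,-\nu}$. So $\Gamma_{\theta,\nu}$ and $\Gamma_{\theta,-\nu}$ form a smooth figure eight.

Their beams join smoothly at both passages through the origin. The phases agree because of the factor $e^{-i\rho L}$. The normals $\mathbf n$ are opposite, which does not matter since $a_0$ is even. Adding the two beams gives a function $u_j\in C_c^\infty(\mathbb R^d)$, for $j=1,\dots,M/2$.

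**Lemma 10.** *Let $H=H_{V^{\rho,K}}$ and $U=\sum_j\zeta_ju_j$ with $|\zeta_j|=1$. Then $(H-\rho^2)U=r_1+r_2$, where*
$$\|U\|\le C\rho M^{1/2},\qquad\|r_1\|\le C\rho^{-1}M^{1/2},\qquad\|\langle x/\rho\rangle^{3/2}r_2\|\le Ce^{-c\sqrt K}(\rho M)^{1/2}.$$

*Proof.* On the support of each beam, the potential equals that beam's $W$. For $\tau_*\ge\tau_0$ this follows from the definition. For $\tau_*\le\tau_0$ both vanish, by (15).

We have $\Delta=J^{-1}\partial_sJ^{-1}\partial_s+\Delta_y+\kappa J^{-1}\partial_{y_1}$. Therefore
$$
\begin{aligned}
e^{-i\rho s}(-\Delta-\rho^2)e^{i\rho s}B={}&\rho^2(J^{-2}-1)B-iJ^{-2}B_\tau-\Delta_yB\\
&-\frac{B_{\tau\tau}}{4\rho^2J^2}+\frac{\kappa_sy_1}{J^3}\Big(i\rho B+\frac{B_\tau}{2\rho}\Big)-\frac\kappa JB_{y_1}.
\end{aligned}
$$
Since $\kappa=O(\rho^{-2})$ and $\kappa_s=O(\rho^{-3})$, the right side equals
$$(-i\partial_\tau-\Delta_y-2\rho^2\kappa y_1)B+O(\rho^{-2}\langle y\rangle^2e^{-|y|/2}).$$
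By (14), the residual of the beam is $e^{i\rho s}(E_1+E_2)$, where
$$|E_1|\le C\rho^{-2}e^{-|y|/4},\qquad|E_2|\le Ce^{-R(\tau)/4}e^{-|y|/4}.$$
Here $E_2$ consists of the terms in which the cutoff is differentiated. For $\tau_*\le1$ we have exactly $E_1=-B_{\tau\tau}/(4\rho^2)$ and $E_2=-[\Delta_y,\chi(y/\sqrt K)]A$. In that region the same bounds hold for all derivatives. Let $r_1$ and $r_2$ collect the terms $E_1$ and $E_2$ respectively.

Use $\chi(\tau_*/\tau_0)$ to split each contribution to $U$, $r_1$ and $r_2$ into an inner and an outer part.

The outer parts have disjoint supports. On them $dx\asymp\rho\,d\tau\,dy$ and $\langle x/\rho\rangle\le C\langle\tau_*\rangle$. Their bounds follow from $T\asymp\rho$ and
$$\int_0^T\langle\tau_*\rangle^3e^{-R(\tau)/2}d\tau\le Ce^{-c\sqrt K}.$$

The inner parts have the form $\sum_\omega e^{i\rho\omega\cdot x}f_\omega(x)$, summed over the $M$ directions $\omega_{\theta,\nu}$. The points $\rho\omega$ are $1$-separated, so $\sum_\omega\langle\xi-\rho\omega\rangle^{-2d}\le C$. By Plancherel and Cauchy–Schwarz,
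$$\Big\|\sum_\omega e^{i\rho\omega\cdot x}f_\omega\Big\|^2\le C\sum_\omega\|f_\omega\|_{H^d}^2 .$$
For $U$, $r_1$ and $r_2$, each summand is respectively $O(\rho)$, $O(\rho^{-3})$ and $O(\rho e^{-c\sqrt K})$. The weight $\langle x/\rho\rangle$ is bounded on these parts. This proves the lemma. ∎

## 7. Refocusing

For the free operator, $\operatorname{Im}G_0(\rho^2+i\eta;\rho,x)=O(\rho^{d-2})$ for all $\eta>0$. The guides increase this by an arbitrarily large factor.

**Proposition 11.** *For each $R_0>0$ there are $c>0$ and $K_1$ with the following property. Fix $K\ge K_1$. Let $\rho\to\infty$ along a sequence, and let the points $x=x(\rho)$ satisfy $|x|\le R_0$. Assume that either $x'=0$ throughout, or $\rho|x'|\to\infty$. Then, for all large $\rho$ in the sequence,*
$$\operatorname{Im}G_{V^{\rho,K}}\big(\rho^2+iK^{-d}\rho^{-1};\rho,x\big)\ge cK\rho^{d-2}.$$

*Proof.* **Step 1: the beams couple to the source.** Near $x$, the function $u_j$ is a sum of two terms $e^{i\rho\omega\cdot x}f_\omega$, with $\omega=\omega_{\theta,\pm\nu}$ and $|\nabla f_\omega|\le C$. Since $\psi(\omega)=1$ and $S=S_{\rho,x}$ is concentrated at scale $1/\rho$,
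$$\langle u_j,S\rangle=u_j(x)+O(1/\rho).$$

Take $K\ge R_0^2$, so that the transverse cutoffs equal $1$ at $x$. At $x$ the profile $a_0$ is evaluated at time $O(R_0/\rho)$. Hence
$$u_j(x)=e^{i\rho x_d\sin\theta}\big(\alpha_+e^{i\phi_j}+\alpha_-e^{-i\phi_j}\big)+O(R_0/\rho),\qquad\phi_j=\rho(\nu\cdot x)\cos\theta .$$
Here $\alpha_\pm$ are products of values of $\sigma$, and $\alpha_\pm\ge\sigma(R_0)^{d-1}$. Taking the real part of the bracket,
$$|\langle u_j,S\rangle|\ge2\sigma(R_0)^{d-1}\cos^2\phi_j-o(1),$$
uniformly in $j$.

We claim that $\sum_j\cos^2\phi_j\ge cM$ for large $\rho$, with $c$ depending only on $d$. This is clear if $x'=0$. Otherwise, a fixed positive proportion of the vectors $\nu$ satisfy $|\nu\cdot x|\ge|x'|/2$. Fix such a $\nu$ and write $\theta=(Kl/\rho-\pi)/2$. The integer $l$ runs over an interval of length $\asymp\rho/K$, and
$$|\partial_l^2\phi_j|\asymp K^2|x'|/\rho.$$
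Van der Corput's estimate gives
$$\sum_le^{2i\phi_j}=O_{K,R_0}\big(\rho^{1/2}+\rho(\rho|x'|)^{-1/2}\big)=o(\rho).$$
So the mean of $\cos^2\phi_j$ over $l$ tends to $1/2$, uniformly in these $\nu$. This proves the claim.

We can therefore choose the phases $\zeta_j$ in Lemma 10 so that
$$\langle U,S\rangle\ge c_0M,$$
where $c_0>0$ depends only on $R_0$ and $d$.

**Step 2: the resolvent is large.** Let $\eta=K^{-d}/\rho$, $z=\rho^2+i\eta$ and $v=(H-z)^{-1}S$. Then
$$\langle U,S\rangle=\langle(H-\bar z)U,v\rangle=\langle i\eta U+r_1+r_2,v\rangle .$$
Apply Lemma 10. Also apply Lemma 7 with $\ell=\rho$ and $\varepsilon=K^{-d}$; by (15), its constant is independent of $K$. For $\rho\ge K^d$ we obtain
$$c_0M\le C\eta\rho M^{1/2}\|v\|+Ce^{-c\sqrt K}K^dM^{1/2}\rho^{(d-1)/2}.$$
The last term is at most $Ce^{-c\sqrt K}K^{2d}M$. This is at most $c_0M/2$ when $K\ge K_1$. Hence
$$\operatorname{Im}G_{V^{\rho,K}}(z;\rho,x)=\eta\|v\|^2\ge\frac{cM}{\eta\rho^2}\ge c'K\rho^{d-2}.\qquad∎$$

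## 8. Proof of Theorem 2

Choose integers $K_n\ge K_0$ so that every integer $K\ge K_0$ occurs infinitely often. We shall choose $k_n\to\infty$ inductively. Put
$$\lambda_n=k_n^{(2-\gamma)/3}\le1,\qquad\rho_n=k_n/\lambda_n,\qquad V_n(x)=\lambda_n^2V^{\rho_n,K_n}(\lambda_nx),\qquad V=\sum_nV_n .$$
By (15), $V_n$ is supported in $\{ck_n\le|x|\le4k_n^\gamma\}$. We take the $k_n$ so sparse that these annuli are disjoint. Since $\gamma-2=b\gamma$,
$$|\partial^\alpha V_n|\le C_\alpha\lambda_n^{2+|\alpha|}=C_\alpha(k_n^\gamma)^{-b(2+|\alpha|)/3}.$$
This gives (4), and in particular $V\in\mathcal V_b$.

Put $\eta_n=K_n^{-d}k_n^{1-\gamma}$ and $z_n=k_n^2+i\eta_n$. Dilation by $\lambda_n$ gives
$$G_{V_n}(z_n;k_n,x)=\lambda_n^{d-2}\,G_{V^{\rho_n,K_n}}\big(\rho_n^2+iK_n^{-d}\rho_n^{-1};\rho_n,\lambda_nx\big). \tag{16}$$
We claim that the $k_n$ can be chosen so that
$$|G_V(z_n;k_n,x)-G_{V_n}(z_n;k_n,x)|\le2k_n^{d-2}\qquad\text{for }|x|\le n. \tag{17}$$

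**Earlier terms.** Let $Q=V_1+\dots+V_{n-1}$, and choose $R_n\ge n$ so that $Q$ is supported in $|x|\le R_n$. After the dilation, $Q$ becomes $\tilde Q=\lambda_n^{-2}Q(\cdot/\lambda_n)$, supported in $|x|\le\ell:=\lambda_nR_n$.

For large $k_n$, we have $\ell\le\rho_n$, and $\rho_n\ell=k_nR_n$ is large. So Lemma 7 applies with this $\ell$. Let $\mathcal R$ be the resolvent on the right of (16). Then
$$\|w^{-2}\tilde Q\|_\infty\,\|w\mathcal Rw\|\le CK_n^dR_n\|Q\|_\infty/k_n\le\tfrac12$$
for large $k_n$. The Born series in $\tilde Q$ therefore converges. With $S=S_{\rho_n,\lambda_nx}$, adding $\tilde Q$ changes the dilated $G$ by at most
$$2\|w^{-2}\tilde Q\|_\infty\|w\mathcal RS\|\,\|w\mathcal R^*S\|\le CK_n^{2d}R_n\|Q\|_\infty\,k_n^{-1}\rho_n^{d-2}.$$
For large $k_n$ this is at most $\rho_n^{d-2}$. After undoing the dilation, the change is at most $k_n^{d-2}$.

**Later terms.** Once $V_1,\dots,V_n$ are fixed, the functions
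$$(H_{Q+V_n}-z_n)^{-1}S_{k_n,x},\qquad |x|\le n,$$
form a compact subset of $L^2$. The sum $\sum_{j>n}V_j$ is bounded by a fixed constant and supported in $|x|\ge ck_{n+1}$. By the resolvent identity, it changes $G$ by at most $1$ if $k_{n+1}$ is large enough. This proves (17).

**Conclusion.** Fix $x$ and $P$, and suppose that (5) fails. Then
$$e_V(k^2,x)=P(k^2)+o(k^{d-1-\gamma}).$$
Fix a large $K$, and consider only those $n$ with $K_n=K$.

The points $\lambda_nx$ satisfy the hypotheses of Proposition 11 with $R_0=|x|+1$, because $\rho_n|\lambda_nx'|=k_n|x'|$. By (16) and (17), for large $n$,
$$\operatorname{Im}G_V(z_n;k_n,x)\ge(cK-2)k_n^{d-2}, \tag{18}$$
with $c>0$ independent of $K$.

Let $\mu$ be the spectral measure of $S_{k_n,x}$ for $H_V$. By Lemma 3 and our assumption, every interval $I\subset[k_n^2/2,2k_n^2]$ of length at most $\eta_n$, open on the left, satisfies
$$\mu(I)\le C_P\,\eta_nk_n^{d-2}+o(k_n^{d-1-\gamma})\le(C_P+1)\,\eta_nk_n^{d-2}$$
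for large $n$. The last step uses $\eta_nk_n^{d-2}=K^{-d}k_n^{d-1-\gamma}$ with $K$ fixed. The total mass of $\mu$ is $O(k_n^d)$. Summing over such intervals gives
$$\operatorname{Im}G_V(z_n;k_n,x)=\int\frac{\eta_n\,d\mu(E)}{(E-k_n^2)^2+\eta_n^2}\le C(C_P+1)k_n^{d-2}+C\eta_nk_n^{d-4}.$$
These constants do not depend on $K$. For large $K$ this contradicts (18), and Theorem 2 is proved. ∎
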